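\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\im}{\operatorname{im}}

\title{The cotangent bundles of Milnor spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The wrapped Fukaya category of a cotangent bundle, or of a plumbing of cotangent bundles, is determined by homotopy-theoretic data. It is a long-standing question whether the symplectic structure also remembers the smooth structure of the base. We answer this question for homotopy spheres of every dimension $n\equiv 3 \pmod 4$: each closed exact Lagrangian in the cotangent bundle of such a sphere is diffeomorphic to the base. Hence two such spheres have symplectomorphic cotangent bundles if and only if they are diffeomorphic. In particular, cotangent bundles distinguish Milnor's exotic $7$-spheres. The new ingredient is a vanishing theorem for the signature of the bordisms produced by generating functions.
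\end{abstract}

\tableofcontents

\section{Introduction}

Cotangent bundles are the basic link between differential and symplectic topology. A diffeomorphism of closed manifolds induces a symplectomorphism of their cotangent bundles, and a central question, going back to Arnold and Eliashberg, asks whether the converse holds.

One difficulty is that the standard invariants cannot see smooth structures. Abouzaid \cite{Abo-loops} identified the wrapped Fukaya category of $T^*M$ with modules over the chains on the based loop space of $M$. Karabas and Lee \cite{KL} extended this to plumbings of cotangent bundles along any quiver. Their formula involves only the quiver, its signs, and the homotopy theory of the punctured cores, so it is unchanged when a core is replaced by its connected sum with an exotic sphere.

The aim of this paper is to show that the symplectic manifold does change, in the basic case where the quiver is a single vertex and the core is a homotopy sphere of dimension $4k-1$.

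Much is known about a closed exact Lagrangian $L\subset T^*M$. The projection $L\to M$ is a homotopy equivalence \cite{Abo-nearby,Kragh}, and even a simple one \cite{AK}. Its normal invariant is $2$-torsion \cite{AACK}. On the other hand, a recent preprint \cite{OpenAI} constructs such an $L$ that is not Hamiltonian isotopic to the zero section. In that example $L$ is still diffeomorphic to the base.

To be more precise, let $\Theta_n$ be the group of oriented homotopy $n$-spheres, and let $bP_{n+1}$ be the subgroup of those bounding parallelizable manifolds. For $n=4k-1\geq 7$, this subgroup is cyclic. It is generated by the Milnor sphere, the boundary of the $E_8$ plumbing of disk cotangent bundles of $S^{2k}$, and its elements are distinguished by the signatures of their parallelizable coboundaries. We show that this signature is controlled by symplectic topology, and we obtain the following theorem.

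\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Let $n\equiv 3\pmod 4$, let $M$ be a homotopy $n$-sphere, and let $L\subset T^*M$ be a closed connected exact Lagrangian. Then the projection $L\to M$ is homotopic to a diffeomorphism.
\end{thm}

As a corollary, two homotopy spheres of dimension $4k-1$ have symplectomorphic cotangent bundles if and only if they are diffeomorphic (Corollary \ref{cor:cotangent}). For example, the fifteen unoriented homotopy $7$-spheres give fifteen pairwise non-symplectomorphic Weinstein structures on $S^7\times\R^7$, all with the same wrapped Fukaya category. We also show that no exotic diffeomorphism of $S^{4k-2}$, $k\geq 2$, is induced by a Hamiltonian isotopy of $T^*S^{4k-2}$ (Corollary \ref{cor:hamiltonian}).

Two directions remain open. We do not treat the Kervaire spheres in dimensions $4k+1$, nor plumbings with more than one core.

Before concluding the introduction, we compare Theorem \ref{thm:intro} with earlier work. Abouzaid \cite{Abo-exotic} and Ekholm, Kragh and Smith \cite{EKS} proved that, in odd dimensions, $T^*M$ determines the class of a homotopy sphere $M$ in $\Theta_n/bP_{n+1}$ up to sign. Further constraints appear in \cite{PS,AACK}. These results concern framed bordism classes and normal invariants, which do not detect $bP_{n+1}$. In particular they say nothing when $n=7$, because $\Theta_7=bP_8\cong\Z/28$. To our knowledge, it was not known for any nontrivial $\Sigma\in bP_{n+1}$ whether $T^*\Sigma$ and $T^*S^n$ are symplectomorphic.

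Our proof starts from the generating functions of tube type of Abouzaid, Courte, Guillermou and Kragh \cite{ACGK}, which are also used in \cite{AACK,AIS}. The new step is Theorem \ref{thm:signature}. Its ingredients have precedents: duality for difference functions is familiar in Legendrian topology \cite{ST}, the form $a\cdot\iota_*a'$ of an involution $\iota$ appears in \cite{BL}, and the algebra is that of surgery on Poincar\'e complexes \cite{Ranicki}. What we add is that they determine the signature of a coboundary of $L$ when $L$ is embedded.

\section{Preliminaries}

We collect the topological results we use in Section \ref{sec:prelim-top} and the symplectic ones in Section \ref{sec:prelim-symp}.

\subsection{Homotopy spheres and framed bordism}\label{sec:prelim-top}

A \emph{framing} of a manifold is a stable trivialization of its tangent bundle. We identify the framed bordism group in dimension $n$ with the stable stem $\pi_n^s$, and write $\im J\subset\pi_n^s$ for the image of the $J$-homomorphism. The sphere $S^n$ always carries the framing that extends over $D^{n+1}$.

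A closed framed $4k$-manifold has signature zero, by Hirzebruch's theorem. The signature is additive under gluing along closed boundary components, by Novikov's theorem.

\begin{thm}[{\cite[Sections 4 and 7]{KM}}]\label{thm:KM}
Let $\Sigma$ be a homotopy sphere of dimension $n=4k-1\geq 7$.
\begin{enumerate}
\item If $\Sigma\in bP_{n+1}$, then $[\Sigma,\varphi]\in\im J$ for every framing $\varphi$ of $\Sigma$.
\item If $\Sigma$ bounds a compact framed manifold of signature zero, then $\Sigma$ is diffeomorphic to $S^n$.
\end{enumerate}
\end{thm}

Let $E\to S^n$ be a smooth bundle of compact manifolds, possibly with boundary. Composing the Becker--Gottlieb transfer \cite{BG} with the map from $E$ to a point gives a stable cohomotopy class
\[\chi(E)\in\pi^0(S^n)=\Z\oplus\pi_n^s .\]
Suppose that $E$ has codimension zero in $S^n\times\R^N$. Let $\xi$ be a vertical vector field on $E$ that points outward along the boundary and is transverse to zero. Then $\chi(E)$ is the Pontryagin--Thom class of $\xi^{-1}(0)\to S^n$, with the normal framing given by $d\xi$. In particular, the component of $\chi(E)$ in $\pi_n^s$ is the framed bordism class of $\xi^{-1}(0)$.

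We write $\kappa\colon\pi_n^s\to K_n(\Z)$ for the unit map to algebraic $K$-theory. The next statement is a special case of the Riemann--Roch theorem of Dwyer, Weiss and Williams.

\begin{thm}[\cite{DWW}]\label{thm:DWW}
Suppose that the fibers $E_x$ have free integral homology. Then the image of $\chi(E)$ in $[S^n,K(\Z)]$ is the alternating sum of the classes of the local systems $H_i(E_x;\Z)$. For $n\geq 2$ these local systems are trivial, so $\kappa$ annihilates the component of $\chi(E)$ in $\pi_n^s$.
\end{thm}

\begin{thm}[\cite{Quillen}]\label{thm:Quillen}
For $n=4k-1$, the restriction of $\kappa$ to $\im J$ is injective.
\end{thm}

\subsection{Symplectic topology}\label{sec:prelim-symp}

A \emph{nearby Lagrangian} is a closed connected embedded exact Lagrangian in the cotangent bundle of a closed connected manifold.

\begin{thm}[\cite{Abo-nearby,Kragh}]\label{thm:homotopy}
The projection of a nearby Lagrangian to the base is a homotopy equivalence.
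\end{thm}

\begin{thm}[\cite{Abo-exotic,EKS}]\label{thm:EKS}
Let $n\geq 5$ be odd. A homotopy sphere that embeds as a Lagrangian in $T^*S^n$ bounds a parallelizable manifold.
\end{thm}

Next, we recall tube functions from \cite{ACGK}. Write $z=(w,v)\in\R\times\R^{N-1}$. A smooth function $f\colon\R^N\to\R$ is \emph{linear at infinity} if $f=w+g(v)$ outside a compact set, for some smooth function $g$. For a family over a compact base, we require one compact set to work for all members.

A \emph{model tube function} is obtained from $w+q(v)$, where $q$ is a nondegenerate quadratic form, by the standard compactly supported birth of two cancelling nondegenerate critical points. One of the two critical values is negative and the other is positive. Its sublevel set $\{f\leq 0\}$ is a half-space with one trivial handle attached.

\begin{dfn}\mbox{}
\begin{enumerate}
\item A \emph{tube function} is a function that can be joined to a model tube function through functions that are linear at infinity and have $0$ as a regular value.
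\item For a smooth family $f=(f_b)_{b\in B}$ of tube functions over a compact manifold $B$, we set
\[C(f):=\{(b,z)\in B\times\R^N \mid f_b(z)<0,\ \nabla f_b(z)=0\},\]
where $\nabla$ is the gradient in $z$. The family is \emph{transverse} if $(b,z)\mapsto\nabla f_b(z)$ is a submersion along $C(f)$.
\end{enumerate}
\end{dfn}

If $f$ is transverse, then $C(f)$ is a compact manifold of dimension $\dim B$, and
\[C(f)\to T^*B,\qquad (b,z)\mapsto (b,\partial_bf(b,z)),\]
is a Lagrangian immersion. We say that $f$ \emph{generates} $L$ if this map is an embedding with image $L$. The exact sequence
\begin{equation}\label{eq:framing}
0\to TC(f)\to TB\oplus\R^N\xrightarrow{\ d(\nabla f)\ }\R^N\to 0
\end{equation}
turns an orientation or a framing of $B$ into one of $C(f)$.

\begin{thm}[\cite{ACGK}]\label{thm:ACGK}
Every nearby Lagrangian in $T^*S^n$ is generated by a transverse family of tube functions over $S^n$.
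\end{thm}

A tube function can be \emph{stabilized} by adding a hyperbolic quadratic form in two new variables, with a cutoff that keeps it linear at infinity. Stabilizing a family does not change the Lagrangian that it generates. Let $\cT$ be the colimit of the spaces of tube functions under stabilization. It is a model for Waldhausen's stable space of tubes; see \cite{ACGK}.

\begin{thm}[\cite{Waldhausen,Bokstedt}]\label{thm:tubes}
For $j>0$ and any base point, $\pi_j(\cT)\otimes\Q\cong\pi_j(BO)\otimes\Q$. In particular, every element of $\pi_{4k-1}(\cT)$ has finite order.
\end{thm}

\section{Framed coboundaries of nearby Lagrangians}\label{sec:coboundaries}

In this section, we reduce Theorem \ref{thm:intro} to the case where the base is the standard sphere, and we construct a framed manifold bounded by several copies of $L$. From now on, $n=4k-1\geq 7$ unless stated otherwise.

\subsection{Reduction to the standard sphere}

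The following is a version of the cut-and-paste argument of \cite{EKS}. We include a proof in order to keep track of orientations.

\begin{lem}\label{lem:reduction}
Let $M$ be an oriented homotopy $n$-sphere. Let $L\subset T^*M$ be a nearby Lagrangian, oriented so that its projection has degree one. Then $L\#(-M)$ embeds as a nearby Lagrangian in $T^*S^n$.
\end{lem}

\begin{proof}
Choose coordinates $x_1,\dots,x_n$ centered at a regular value of the projection. Then $L$ meets the fiber $\{x=0\}$ transversely in finitely many points.

Let $V_t$ be compactly supported vector fields on this fiber, whose coordinate we call $\eta$. The Hamiltonian $\langle x,V_t(\eta)\rangle$, cut off in $x$, preserves the fiber and acts on it, up to sign, by the flow of $V_t$. We may therefore assume that the intersection points are $c_i\,dx_1$ for distinct numbers $c_i$.

Near $x=0$, the Lagrangian is a union of graphs of forms $dh_i$, with $h_i=c_ix_1+O(|x|^2)$. Cutting off the error terms in a sufficiently small ball changes these forms by a $C^0$-small amount, so the graphs remain disjoint. Thus we may assume that, over a ball $U$, the Lagrangian is the union of the graphs of $c_i\,dx_1$.

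Let $\Sigma:=-M$. Since $\Sigma$ is a twisted sphere, $M\#\Sigma$ is obtained by cutting $M$ along a disk in $U\cap\{x_1=0\}$ and regluing by a compactly supported diffeomorphism of that disk. The function $x_1$ remains smooth and without critical points on the reglued ball. Hence the graphs of $c_i\,dx_1$, together with the part of $L$ lying over the complement of $U$, form an embedded Lagrangian $L'\subset T^*(M\#\Sigma)=T^*S^n$.

Each sheet of $L$ has been reglued by the same diffeomorphism. This changes $L$ by a connected sum with $\Sigma$ or with $-\Sigma$, according to the sign of the sheet. The signs add up to the degree, so $L'\cong L\#\Sigma$. It is simply connected by Theorem \ref{thm:homotopy}, and therefore exact.
\end{proof}

\subsection{Extension of the generating function}

\begin{dfn}\label{dfn:admissible}
Let $B$ be a compact manifold with boundary. A family $f$ of tube functions over $B$ is \emph{admissible} if it satisfies the following conditions:
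\begin{enumerate}[label=(\roman*)]
\item It is transverse.
\item On a collar of $\partial B$ it is independent of the collar coordinate, and its restriction to $\partial B$ generates an embedded Lagrangian in $T^*\partial B$.
\item If two distinct points of $C(f)$ have the same image in $T^*B$, then $f$ takes different values at them.
\item Some $f_b$ has exactly one critical point with negative value, and this point is nondegenerate.
\end{enumerate}
\end{dfn}

Let $B_m$ be the complement of $m$ disjoint open balls in $S^{n+1}$. We identify the boundary of each ball with $S^n$.

\begin{prp}\label{prp:extension}
Let $L\subset T^*S^n$ be a nearby Lagrangian. There exist a transverse family $f^0$ of tube functions generating $L$, an integer $m\geq 1$, and an admissible family $f$ over $B_m$ that restricts to $f^0$ on each boundary component.
\end{prp}

\begin{proof}
Theorem \ref{thm:ACGK} gives a family $f^0$. By Theorem \ref{thm:tubes}, its class in $\pi_n(\cT)$ is killed by some $m\geq 1$. A null-homotopy exists at a finite stage of the colimit. So, after stabilizing $f^0$, its $m$ copies on $\partial B_m$ extend to a smooth family $f$ of tube functions over $B_m$. We choose the extension to be constant in the collar direction, which gives (ii). After a homotopy near an interior point, we may also assume that some $f_b$ is a model tube function, which gives (iv).

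Conditions (i) and (iii) already hold over the collar. A small compactly supported perturbation over the interior preserves (ii), (iv), and the property of being a family of tube functions. A generic such perturbation satisfies (i).

Once (i) holds, $C(f)\to T^*B_m$ is an immersion of a compact manifold. The pairs forming its double points therefore stay away from the diagonal, even after further small perturbations. The $1$-jets of $f$ at two distinct points $(b,z)$ and $(b,z')$ can be perturbed independently. A failure of (iii) is a solution of
\[\nabla f_b(z)=\nabla f_b(z')=0,\qquad \partial_bf(b,z)=\partial_bf(b,z'),\qquad f_b(z)=f_b(z').\]
These are $\dim B_m+2N+1$ equations in $\dim B_m+2N$ unknowns. By Sard's theorem, a generic perturbation has no solutions.
\end{proof}

\subsection{Strategy of the proof}\label{sec:strategy}

Fix the data of Proposition \ref{prp:extension}. By \eqref{eq:framing}, the family $f^0$ gives a framing $\varphi$ of $L$. The framing of $S^{n+1}$ restricts to a framing of $B_m$ and gives a framing of $W:=C(f)$. With the boundary orientation, we have
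\begin{equation}\label{eq:boundary}
\partial W=m\text{ copies of }-(L,\varphi)
\end{equation}
as framed manifolds. The proof of Theorem \ref{thm:intro} now has three parts:
\begin{enumerate}
\item In Section \ref{sec:signature}, we show that $\sign(W)=0$.
\item In Section \ref{sec:class}, we show that $(L,\varphi)$ itself bounds a framed manifold $Y$.
\item In Section \ref{sec:main}, we compare $W$ with $m$ copies of $Y$ and find that $\sign(Y)=0$.
\end{enumerate}
We have no control over $m$. This does no harm, since the signature takes values in the torsion-free group $\Z$.

\section{The signature of the coboundary}\label{sec:signature}

We state the vanishing theorem and set up the difference function in Section \ref{sec:difference}. We prove the theorem in Section \ref{sec:proof-signature}. Homology has rational coefficients throughout this section.

\subsection{The vanishing theorem and the difference function}\label{sec:difference}

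\begin{thm}\label{thm:signature}
Let $B$ be a compact, connected, simply connected, oriented $4k$-manifold with $H_{2k}(B)=0$. Let $f$ be an admissible family over $B$, and suppose that the boundary of $W:=C(f)$ is a disjoint union of homotopy spheres. Then $\sign(W)=0$.
\end{thm}

We first construct a compact domain for the difference function. Choose $R$ so that $f_b=w+g_b(v)$ whenever $|v|\geq R-1$ or $|w|\geq R$. Since $0$ is a regular value of every $f_b$, there is $\epsilon_0>0$ such that $f<-\epsilon_0$ on $W$. Choose a diffeomorphism $\rho\colon(-\infty,0)\to\R$ that is the identity on $(-\infty,-\epsilon_0]$, and set
\[U:=\{(b,z)\mid f_b(z)<0,\ |v|\leq R\},\qquad u:=\rho\circ f\colon U\to\R .\]
The function $u$ is proper, its fiberwise critical set is $W$, and it agrees with $f$ near $W$. Choose $r>0$ such that $|u|<r$ on $W$, and put $c:=2r$. On $U\times_BU$, define
\[\delta(b,z,z'):=u(b,z)-u(b,z'),\qquad \sigma(b,z,z'):=u(b,z)+u(b,z'),\]
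and let
\[X:=\{|\delta|\leq c,\ |\sigma|\leq 2c\}\subset U\times_BU .\]
This is a compact set of dimension $2j$, where $j:=2k+N$. We orient it as a subset of $B\times\R^N\times\R^N$. The involution $\iota(b,z,z'):=(b,z',z)$ preserves $X$ and satisfies $\delta\circ\iota=-\delta$. We write
\[X^{[s,t]}:=X\cap\delta^{-1}[s,t],\qquad X^s:=X\cap\delta^{-1}(s).\]
We call the loci $|\sigma|=2c$, $|v|=R$ and $|v'|=R$ the \emph{side faces} of $X$.

\begin{lem}\label{lem:domain}\mbox{}
\begin{enumerate}
\item $X\to B$ is a bundle of manifolds with corners, and $\delta$ has no fiberwise critical points on the side faces or on their intersections.
\item $H_j(X,X^{-c})=0$.
\end{enumerate}
\end{lem}

\begin{proof}
If $|\sigma|=2c$, then $|u|\geq r$ at both $z$ and $z'$, so $u$ is fiberwise regular at both points. Where $|v|=R$, we have $\partial u/\partial w>0$, and likewise where $|v'|=R$. Hence, at any point of the side faces, the fiberwise differentials of $\delta$ and of the functions defining the faces through that point are linearly independent. If $|\delta|=c$, then $|u|\geq r$ at one of $z$ and $z'$, so $\delta$ is fiberwise regular there. Part (1) follows from Ehresmann's theorem.

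For (2), take $b$ as in Definition \ref{dfn:admissible}(iv), and let $i$ be the index of the critical point. On the fiber $X_b$, the function $\delta$ has a single critical point. It is nondegenerate of index $i+(N-i)=N$. So the homology of $(X_b,X_b^{-c})$ is one-dimensional and lies in degree $N$. Since $B$ is simply connected, the Serre spectral sequence gives $H_j(X,X^{-c})\cong H_{2k}(B)=0$.
\end{proof}

We regard $W$ as a submanifold of $X$ through the diagonal $(b,z)\mapsto(b,z,z)$.

\begin{lem}\label{lem:critical}\mbox{}
\begin{enumerate}
\item $W$ is a Morse--Bott critical submanifold of $\delta$, whose negative bundle is trivial of rank $N$.
\item There is $\epsilon>0$ such that the critical set of $\delta$ in $X^{[-\epsilon,\epsilon]}$ is exactly $W$.
\item The critical set of the restriction of $\delta$ to $X|_{\partial B}$ is exactly $\partial W$.
\end{enumerate}
\end{lem}

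\begin{proof}
Near $W$, put $s:=(z+z')/2$, $y:=z-z'$ and $p:=\nabla f_b(s)$. By transversality, $p$ and $y$ form a system of normal coordinates to $W=\{p=y=0\}$. In these coordinates,
\begin{equation}\label{eq:hessian}
\delta=\langle p,y\rangle+O(|y|^3),\qquad \iota(p,y)=(p,-y).
\end{equation}
This proves (1), with negative bundle $E^-:=\{y=-p\}$.

A point $(b,z,z')$ is critical for $\delta$ if and only if $(b,z)$ and $(b,z')$ lie in $W$ and have the same image in $T^*B$. By (1), the critical points with $z\neq z'$ form a compact set. By Definition \ref{dfn:admissible}(iii), $\delta$ does not vanish on this set, which proves (2).

The same description of critical points applies over $\partial B$. There the generated Lagrangian is embedded, so every critical point has $z=z'$. This proves (3).
\end{proof}

\subsection{Proof of the vanishing theorem}\label{sec:proof-signature}

Let $Z$ be a compact oriented manifold with corners, of dimension $d$, and let $Z^-$ and $Z^+$ be two disjoint faces. There is an intersection pairing
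\[H_i(Z,Z^-)\times H_{d-i}(Z,Z^+)\to\Q .\]
By Lefschetz duality, it is perfect when the rest of $\partial Z$ is a product cobordism from $\partial Z^-$ to $\partial Z^+$. We apply this to the pieces $X^{[s,t]}$. Set
\[H:=H_j(X^{[-\epsilon,\epsilon]},X^{-\epsilon}),\qquad \beta(a,a'):=a\cdot\iota_*a' ,\]
where $\iota_*a'\in H_j(X^{[-\epsilon,\epsilon]},X^{\epsilon})$.

\begin{lem}\label{lem:form}
Up to an overall sign, $(H,\beta)$ is isomorphic to $H_{2k}(W)$ with its intersection form.
\end{lem}

\begin{proof}
By Lemmas \ref{lem:domain} and \ref{lem:critical}, we can choose a gradient-like vector field for $\delta$ that is reversed by $\iota$, is tangent to the side faces and to $X|_{\partial B}$, and has $E^-$ as its descending bundle along $W$. Morse--Bott theory gives a Thom isomorphism $T\colon H_{2k}(W)\to H$. It sends a cycle to the union of the descending disks of its points.

Let $\alpha$ and $\alpha'$ be transverse cycles in the interior of $W$. Then $\iota_*T\alpha'$ is the union of the ascending disks of the points of $\alpha'$. It meets $T\alpha$ transversely, and exactly at the points of $\alpha\cap\alpha'$.

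At each such point, the intersection sign differs from the sign in $W$ by a universal factor and by the comparison of the orientations of $TW\oplus E^-\oplus\iota E^-$ and $TX$. The orientation of $W$ is defined by \eqref{eq:framing}, and in the coordinates \eqref{eq:hessian} the spaces $E^-$ and $\iota E^-$ are fixed subspaces of $\R^N\oplus\R^N$. So this comparison depends only on $k$ and $N$. In particular, it is the same on all components of $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:signature}]
Since $\partial W$ consists of homotopy spheres, Lemma \ref{lem:form} shows that $\beta$ is symmetric and nondegenerate. It suffices to find an isotropic subspace of $H$ of at least half its dimension.

By excision, the exact sequence of the triple $(X^{[-c,\epsilon]},X^{[-c,-\epsilon]},X^{-c})$ contains
\[H_j(X^{[-c,\epsilon]},X^{-c})\xrightarrow{\ q\ }H\xrightarrow{\ \partial\ }H_{j-1}(X^{[-c,-\epsilon]},X^{-c}).\]
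Let $K:=\im q=\ker\partial$.

\smallskip
\noindent\emph{The subspace $K$ is isotropic.}
Let $a=q(\tilde a)$ and $a'=q(\tilde a')$. The class $\tilde a$ is carried by $\{\delta\leq\epsilon\}$, and $\iota_*\tilde a'$ is carried by $\{\delta\geq-\epsilon\}$. Their intersection number in $X$ is therefore computed in $X^{[-\epsilon,\epsilon]}$, where it equals $\beta(a,a')$. On the other hand, this number depends on $\tilde a$ only through its image in $H_j(X,X^{-c})$, and that group vanishes by Lemma \ref{lem:domain}(2). Hence $\beta(a,a')=0$.

\smallskip
\noindent\emph{The subspace $K$ has at least half the dimension of $H$.}
Consider the pairing
\begin{equation}\label{eq:perfect}
H_{j-1}(X^{[-c,-\epsilon]},X^{-c})\times H_{j+1}(X^{[-c,-\epsilon]},X^{-\epsilon})\to\Q .
\end{equation}
Apart from $X^{-c}$ and $X^{-\epsilon}$, the boundary of $X^{[-c,-\epsilon]}$ consists of side faces and of the part over $\partial B$. By Lemmas \ref{lem:domain}(1) and \ref{lem:critical}(3), $\delta$ has no critical points on these faces or on their intersections. They form a product cobordism, so \eqref{eq:perfect} is perfect.

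Let $e\in H_{j+1}(X^{[-c,-\epsilon]},X^{-\epsilon})$. Its boundary $\partial e$ is a $j$-cycle in $X^{-\epsilon}$. Thus $\iota(\partial e)$ is a $j$-cycle in $X^{\epsilon}$, and it defines a class $\lambda(e)\in H$. Let $I:=\im\lambda$. Each $\lambda(e)$ is represented by an absolute cycle, so $I\subset K$.

For $a\in H$, we have
\[\beta(a,\lambda(e))=a\cdot\partial e=\pm\,\partial a\cdot e .\]
Indeed, up to sign both sides are the intersection number, inside the hypersurface $X^{-\epsilon}$, of the boundaries of cycles representing $a$ and $e$. Since \eqref{eq:perfect} is perfect, it follows that $I^\perp=\ker\partial=K$. Therefore
\[\dim K=\dim H-\dim I\geq\dim H-\dim K .\]
So $\beta$ has signature zero, and $\sign(W)=0$ by Lemma \ref{lem:form}.
\end{proof}

\begin{rmk}
Embeddedness of the Lagrangian over $\partial B$ is what makes \eqref{eq:perfect} perfect. A double point would give a critical point of $\delta$ on $X|_{\partial B}$, and the dimension count above would fail. Double points over the interior of $B$ are harmless.
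\end{rmk}

\section{The framed bordism class of a nearby Lagrangian}\label{sec:class}

In this section, we show that the framed manifold $(L,\varphi)$ of Section \ref{sec:strategy} is null-bordant.

\begin{lem}\label{lem:Ktheory}
We have $\kappa[L,\varphi]=0$ in $K_n(\Z)$.
\end{lem}

\begin{proof}
Choose $R$ for the family $f^0$ as in Section \ref{sec:difference}. For large $t_0$, set
\[E:=\{(x,z)\in S^n\times\R^N\mid -t_0\leq f^0_x(z)\leq 0,\ |v|\leq R\}.\]
After rounding corners, $E\to S^n$ is a bundle of compact manifolds. Deforming $f^0_x$ to a model tube function shows that each fiber is a disk with one handle attached. It has the homotopy type of a sphere, so its integral homology is free.

Put $t:=f^0_x(z)$. If $t_0$ is large enough, then $(t,v)$ are fiberwise coordinates near the side $\{|v|=R\}$ and near the collar $\{t\leq -t_0+1\}$, because $f^0_x=w+g_x(v)$ there. By a partition of unity, we choose a vertical vector field $\xi_0$ on $E$ such that
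\begin{itemize}
\item $\xi_0=\nabla f^0$ near $C(f^0)$,
\item $df^0(\xi_0)>0$ away from $C(f^0)$, and
\item $\xi_0=\partial_t+v\cdot\partial_v$ near the side and on the collar.
\end{itemize}
This field points outward except along the bottom $\{t=-t_0\}$.

On the collar, replace $\partial_t$ by $h(t)\partial_t$. Here $h(-t_0)<0$, $h=1$ near $-t_0+1$, and $h$ has a single zero, at which $h'>0$. The resulting field $\xi$ points outward everywhere. Its zero set is the union of $C(f^0)\cong L$ and one section of $E$. Along this section the linearization of $\xi$ has positive eigenvalues, so the section contributes $1\in\pi^0(S^n)$.

It follows that the component of $\chi(E)$ in $\pi_n^s$ is $[L,\varphi]$. The lemma now follows from Theorem \ref{thm:DWW}.
\end{proof}

\begin{prp}\label{prp:null}
We have $[L,\varphi]=0$ in $\pi_n^s$.
\end{prp}

\begin{proof}
By Theorems \ref{thm:homotopy} and \ref{thm:EKS}, $L$ is a homotopy sphere in $bP_{n+1}$. By Theorem \ref{thm:KM}(1), $[L,\varphi]\in\im J$. Now apply Lemma \ref{lem:Ktheory} and Theorem \ref{thm:Quillen}.
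\end{proof}

\begin{rmk}
For $n=7$ and $n=11$, we have $\pi_n^s=\im J$, so Theorem \ref{thm:EKS} is not needed.
\end{rmk}

\section{The diffeomorphism type of nearby Lagrangians}\label{sec:main}

We prove the main theorem in Section \ref{sec:main-theorem} and give applications in Section \ref{sec:applications}.

\subsection{The main theorem}\label{sec:main-theorem}

\begin{thm}\label{thm:main}
Let $n\equiv 3\pmod 4$, let $M$ be a homotopy $n$-sphere, and let $L\subset T^*M$ be a nearby Lagrangian. Then the projection $L\to M$ is homotopic to a diffeomorphism.
\end{thm}

\begin{proof}
By Theorem \ref{thm:homotopy}, $L$ is a homotopy sphere, and we may orient $L$ and $M$ so that the projection has degree one. Maps between homotopy $n$-spheres are classified by their degree. So it suffices to find an orientation-preserving diffeomorphism from $L$ to $M$. For $n=3$, this follows from the Poincar\'e conjecture.

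Let $n=4k-1\geq 7$. We must show that $L\#(-M)$ is the standard sphere. By Lemma \ref{lem:reduction}, it is enough to prove that every nearby Lagrangian $L\subset T^*S^n$ is diffeomorphic to $S^n$.

Take $\varphi$, $m$ and $W$ as in Section \ref{sec:strategy}. The manifold $B_m$ is simply connected and satisfies $H_{2k}(B_m;\Q)=0$. Hence $\sign(W)=0$ by Theorem \ref{thm:signature}.

By Proposition \ref{prp:null}, there is a compact framed manifold $Y$ with boundary $(L,\varphi)$. By \eqref{eq:boundary}, gluing $m$ copies of $Y$ to $W$ gives a closed framed manifold. Its signature vanishes, so Novikov additivity gives
\[0=\sign(W)+m\cdot\sign(Y)=m\cdot\sign(Y).\]
Thus $\sign(Y)=0$, and $L$ is diffeomorphic to $S^n$ by Theorem \ref{thm:KM}(2).
\end{proof}

\subsection{Applications}\label{sec:applications}

\begin{cor}\label{cor:cotangent}
Let $M$ and $M'$ be homotopy spheres of dimension $n\equiv 3\pmod 4$. Then $T^*M$ and $T^*M'$ are symplectomorphic if and only if $M$ and $M'$ are diffeomorphic.
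\end{cor}

\begin{proof}
A symplectomorphism $T^*M'\to T^*M$ sends the zero section to a Lagrangian, which is exact because $M'$ is simply connected. Theorem \ref{thm:main} then shows that $M'$ is diffeomorphic to $M$. Conversely, a diffeomorphism lifts to a symplectomorphism.
\end{proof}

\begin{rmk}
The wrapped Fukaya categories of all these cotangent bundles are generated by one object with endomorphism algebra $\Z[z]$, where $|z|=1-n$; see \cite{Abo-loops,KL}. For $n=7$, the underlying smooth manifold is always $S^7\times\R^7$, and the $28$ elements of $\Theta_7$ form $15$ classes up to orientation. This gives the fifteen Weinstein structures mentioned in the introduction.
\end{rmk}

\begin{cor}\label{cor:covers}
Let $M$ be a closed manifold of dimension $n\equiv 3\pmod 4$ whose universal cover is a homotopy sphere. Then the universal cover of any nearby Lagrangian $L\subset T^*M$ is diffeomorphic to that of $M$.
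\end{cor}

\begin{proof}
By Theorem \ref{thm:homotopy}, the preimage of $L$ in $T^*\widetilde M$ is the universal cover of $L$. It is a nearby Lagrangian, so Theorem \ref{thm:main} applies.
\end{proof}

We conclude with a statement about parametrizations of the zero section. Earlier results of this type, which do not detect $bP_{4k}$, appear in \cite{EKS,DRE}.

\begin{cor}\label{cor:hamiltonian}
Let $k\geq 2$, and let $(h_t)_{t\in[0,1]}$ be a Hamiltonian isotopy of $T^*S^{4k-2}$ such that $h_0$ is the identity and $h_1$ preserves the zero section. Then $\psi:=h_1|_{S^{4k-2}}$ is smoothly isotopic to the identity.
\end{cor}

\begin{proof}
After reparametrizing, we may assume that the Hamiltonian vanishes for $t$ near $0$ and $1$. The Lagrangian suspension of $h_t(S^{4k-2})$ is an embedded Lagrangian cylinder in $T^*(S^{4k-2}\times[0,1])$ that agrees with the zero section near both ends. Extending it by the zero section over two disks gives a Lagrangian embedding of the twisted sphere $D^{4k-1}\cup_\psi D^{4k-1}$ in $T^*S^{4k-1}$. This sphere is standard by Theorem \ref{thm:main}.

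The map $\psi$ preserves orientation, since $h_1$ acts trivially on homology. By Cerf's theorem \cite{Cerf}, the twisted sphere construction is an isomorphism $\pi_0\operatorname{Diff}^+(S^{4k-2})\to\Theta_{4k-1}$. Hence $\psi$ is isotopic to the identity.
\end{proof}

\end{document}
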